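\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ep}{\epsilon}

\begin{document}
\title[The central difference level set method]{Convergence of the Central Difference Level Set Method for Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level set method of Osher and Sethian for mean curvature flow in its plain form, with central differences in space and the forward Euler method in time. For Lipschitz initial data that are constant outside a bounded set, we prove that it converges locally uniformly to the viscosity solution, in every dimension and past all singularities. The time step restriction is parabolic, and in the plane it is the customary one. The scheme is not monotone, and it uses no regularization, artificial viscosity or wide stencil.
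\end{abstract}

\maketitle

\section{Introduction}
Interfaces moving by mean curvature arise in materials science, image processing and geometry. They may pinch off or vanish, which makes them hard to track directly. The level set method of Osher and Sethian \cite{OS} avoids this difficulty by solving
\begin{equation}\label{pde}
u_t=\Delta u-\frac{\nabla u\cdot D^2u\,\nabla u}{|\nabla u|^2}\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
on a fixed grid. Evans--Spruck \cite{ES} and Chen--Giga--Goto \cite{CGG} proved that \eqref{pde} has a unique viscosity solution for all time. The textbook discretization \cite[Chapter 4]{OF} replaces the gradient and the Hessian by central differences. Whether it converges to the viscosity solution is a basic question about the method.

The general convergence theorem of Barles--Souganidis \cite{BS} requires monotonicity, which central differences lack. Earlier convergence results therefore concern other schemes. Crandall--Lions \cite{CL} constructed a monotone scheme with a regularization parameter and a stencil that widens as the grid is refined, and Deckelnick \cite{De} estimated its error. The median scheme of Oberman \cite{Ob} and the semi-Lagrangian scheme of Carlini et al. \cite{CFF} also use wide stencils. Finite element methods have been analyzed for a regularized equation, with the mesh size small relative to the regularization; see \cite{DDE}. For uniformly elliptic Bellman equations, non-monotone methods with narrow stencils are found in Smears--S\"uli \cite{SS} and Feng--Lewis \cite{FL}; see also Basti--Camilli \cite{BC} for recent work on non-monotone schemes. Equation \eqref{pde}, however, is degenerate everywhere and singular where $\nabla u=0$. As far as we know, convergence of the central scheme has remained open even in the plane.

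We prove this convergence for all $n\ge2$ (Theorem \ref{main}), under the condition
\begin{equation}\label{cfl}
\lambda:=\frac{\Delta t}{h^2}\le\lambda_0<\frac1{4(n-1)^2}.
\end{equation}
No smoothness of the flow is assumed, and the level sets may fatten.

Our starting point is the Hessian recovery of Guo, Zhang and Zhao \cite{GZZ}. They obtain a Hessian by recovering a gradient twice. On a translation invariant mesh the two factors are commuting difference quotients, which can be moved onto a test function. They use this for linear elliptic problems. We use it for quadratic expressions in the recovered Hessian, and find that these have a divergence structure up to a remainder of favorable sign. As a result, the discrete Dirichlet energy satisfies a version of Huisken's monotonicity formula \cite{Hu}, which gives a uniform H\"older bound. That bound allows us to prove an approximate chain rule, and hence to localize the energy estimate to a band of level sets. We then identify the limit by adapting the avoidance argument for Brakke flows of Ilmanen \cite{Il} and Ambrosio--Soner \cite{AS}. Testing a non-divergence equation with the Laplacian, as we do, is the classical device of Miranda and Talenti that also underlies \cite{SS}.

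\section{Preliminaries}
This section fixes the notation and recalls the notion of solution.

\subsection{Notation}
Let $0<h\le1$, and let $e_1,\dots,e_n$ be the coordinate vectors. A grid function is a real function on $h\mathbb{Z}^n$ that is constant outside a finite set. A sum $\sum$ without indices runs over all nodes $z\in h\mathbb{Z}^n$. An edge joins two nodes at distance $h$. For a function $\psi$ on $\R^n$, let $[\psi]_j(z)$ be the maximum of $|D^j\psi|$ on the ball of radius $2h$ about $z$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $h$ and $\Delta t$, and $O(\cdot)$ has the corresponding meaning.

For symmetric matrices we use the Frobenius product $S:S'$ and norm $|S|$, and we set
\[
S^\sharp=(\tr S)I-S,\qquad \sigma(S)=\sum_{i<j}(S_{ii}S_{jj}-S_{ij}^2)=\tfrac12\big((\tr S)^2-|S|^2\big).
\]
Let $\nu$ be a unit vector, $\Pi=I-\nu\otimes\nu$, and $\alpha=\nu\cdot S^\sharp\nu=\tr(\Pi S\Pi)$. In an orthonormal basis containing $\nu$ one reads off
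\begin{gather}
2\big(\alpha\tr S-\sigma(S)\big)=\alpha^2+|\Pi S\Pi|^2+2|\Pi S\nu|^2,\qquad \alpha^2\le(n-1)|\Pi S\Pi|^2,\label{alg1}\\
\alpha\nu=S^\sharp\nu+\Pi S\nu.\label{alg2}
\end{gather}

\subsection{Viscosity solutions}
We call a unit vector $\nu$ a \emph{direction} of $p\in\R^n$ if $p=|p|\nu$. Thus every unit vector is a direction of $0$.

\begin{definition}
A continuous function $u$ is a viscosity subsolution of the equation in \eqref{pde} if, whenever $\varphi$ is smooth and $u-\varphi$ has a strict local maximum at a point with $t>0$, we have $\varphi_t\le\nu\cdot(D^2\varphi)^\sharp\nu$ there for some direction $\nu$ of $\nabla\varphi$. It is a viscosity solution if $u$ and $-u$ are both subsolutions.
\end{definition}

Throughout, $u_0$ is Lipschitz and constant outside a bounded set, and $T>0$ is fixed. We use the following known fact \cite{CGG,ES,GGIS}: problem \eqref{pde} has exactly one viscosity solution that is bounded and uniformly continuous on $\R^n\times[0,T]$.

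\section{The central difference method}
For a grid function $v$, a node $z$ and a sign $\ep=\pm1$, let $a_i^\ep=v(z+\ep he_i)-v(z)$. We work with undivided differences. The recovered gradient $G$ and Hessian $H$ have the entries
\[
G_iv=\tfrac12(a_i^+-a_i^-),\qquad H_{ii}v=a_i^++a_i^-,\qquad H_{ij}v=G_i(G_jv)\quad(i\ne j).
\]
For a quadratic polynomial they equal $h\nabla v$ and $h^2D^2v$. We omit $v$ when it is clear from the context.

Let $t_k=k\Delta t$. The method starts from $u^0=u_0$ on the grid and sets
\begin{equation}\label{scheme}
u^{k+1}=u^k+\lambda\xi^k,\qquad \xi^k=\tr Hu^k-\nu^k\cdot(Hu^k)\nu^k,
\end{equation}
where $\nu^k(z)$ is a direction of $Gu^k(z)$. Where $Gu^k(z)=0$, any choice of $\nu^k(z)$ is allowed. In particular one may take $\xi^k=\frac{n-1}{n}\tr Hu^k$ there. We denote by $u_h$ the interpolant of the $u^k$ that is piecewise multilinear in space and piecewise linear in time.

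Two examples illustrate the definition.

{\em Example 1}. Let $n=2$ and $Gu^k\neq0$. Then
\[
\xi^k=\frac{G_2^2H_{11}-2G_1G_2H_{12}+G_1^2H_{22}}{G_1^2+G_2^2},
\]
where $G_i$ and $H_{ij}$ stand for their values on $u^k$. If $u^k(ih,jh)=U_{i-j}$ near the node, then $\xi^k$ is $-\frac14$ times the fourth difference of $U$. Hence the scheme is not monotone, however small the time step.

{\em Example 2}. For $u_0=(1-|x|^2)_+$ the solution is $u=(1-|x|^2-2(n-1)t)_+$. Suppose that we set $\xi^k=0$ wherever $Gu^k=0$. By symmetry, $u^k(0)=1$ for all $k$, and uniform convergence fails. Thus some rule at critical nodes, such as the one in \eqref{scheme}, is needed.

We now derive the summation formulas on which the analysis rests. For $i\neq j$, the mixed differences on the four squares at $z$ in the $(i,j)$ plane are
\[
m_{ij}^{\ep\eta}=\ep\eta\big(v(z+\ep he_i+\eta he_j)-v(z)-a_i^\ep-a_j^\eta\big),\qquad \ep,\eta=\pm1 .
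\]
Their mean is $H_{ij}$. Let $m=\max|m_{ij}^{\ep\eta}|$ and
\[
V^2=\frac14\sum_{i<j}\sum_{\ep,\eta}(m_{ij}^{\ep\eta}-H_{ij})^2,\qquad
V_{ij}=\frac14\sum_{\ep,\eta}\ep\, m_{ij}^{\ep\eta}=\frac12G_j(H_{ii}v).
\]
The sign patterns $1,\ep,\eta$ are orthogonal, so $\sum_{i\ne j}V_{ij}^2\le V^2$. Define a positive semidefinite matrix $\cE$, its trace $E$, and a vector $J$ by
\begin{gather*}
\cE=G\otimes G+\tfrac14\operatorname{diag}(H_{11}^2,\dots,H_{nn}^2),\qquad E=\tr\cE=\frac12\sum_{i,\ep}(a_i^\ep)^2,\\
J=H^\sharp G-\frac12\sum_{i\ne j}H_{ii}V_{ij}\,e_j .
\end{gather*}
Finally, let $d(z)$ be the maximum of $|v(z')-v(z)|$ over the stencil points $z'=z\pm he_i$ and $z'=z\pm he_i\pm he_j$, $i\ne j$. Then $d$ is comparable to $|G|+|H|+V$, and $d(z)^2\lesssim\sum_{|z'-z|\le h}E(z')$.

\begin{lemma}\label{parts}
For every grid function $v$ and every $\psi\in C^3(\R^n)$,
\begin{align}
\sum\psi\,(\sigma(H)-V^2)&=-\frac{h^2}2\sum(D^2\psi)^\sharp:\cE+O\Big(\sum h^3[\psi]_3d^2\Big),\label{p1}\\
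h\sum\nabla\psi\cdot J&=h^2\sum(D^2\psi)^\sharp:\cE+O\Big(\sum\big(h^2[\psi]_2\,dm+h^3[\psi]_3d^2\big)\Big).\label{p2}
\end{align}
\end{lemma}

\begin{proof}
Both formulas are sums over the coordinate planes, so it suffices to treat the $(1,2)$ plane. Here and later we abbreviate
\begin{equation}\label{plane}
P=G_1v,\quad Q=G_2v,\quad A=H_{11}v,\quad B=H_{22}v,\quad M=H_{12}v .
\end{equation}
This plane contributes
\begin{equation}\label{contr}
\partial_{22}\psi\,(P^2+\tfrac14A^2)+\partial_{11}\psi\,(Q^2+\tfrac14B^2)-2\,\partial_{12}\psi\,PQ
\end{equation}
to $(D^2\psi)^\sharp:\cE$, and it contributes $\sum_{\ep,\eta}\big(a_1^\ep a_2^\eta-\frac14(m_{12}^{\ep\eta})^2\big)$ to $\sigma(H)-V^2$.

We regroup the left side of \eqref{p1} by squares. On a square with mixed difference $\hat m$, write the forward differences along the horizontal sides as $p_\pm=\bar p\pm\hat m/2$, and those along the vertical sides as $q_\pm=\bar q\pm\hat m/2$. Let $\psi^{\ep\eta}$ be the values of $\psi$ at the corners. The square contributes
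\[
\sum_{\ep,\eta}\psi^{\ep\eta}\Big(\ep\eta\,p_\eta q_\ep-\frac{\hat m^2}4\Big)
=\sum_{\ep,\eta}\psi^{\ep\eta}\Big(\eta\,\frac{p_+^2-p_-^2}4+\ep\,\frac{q_+^2-q_-^2}4+\ep\eta\,\bar p\bar q\Big).
\]
After summation, the squared difference on a horizontal edge has the coefficient $-\frac12h^2\partial_{22}\psi$, that on a vertical edge has $-\frac12h^2\partial_{11}\psi$, and $\bar p\bar q$ has $h^2\partial_{12}\psi$, all up to $O(h^3[\psi]_3)$. Split each edge term equally between its endpoints, and distribute the four terms of $\bar p\bar q=\frac14\sum_{\ep,\eta} p_\eta q_\ep$ to their corners. This gives $-\frac12h^2$ times \eqref{contr} and proves \eqref{p1}.

For \eqref{p2}, let $Y(z)=\frac12a_2^+(z)\big(P(z)+P(z+he_2)\big)$. Since $G_1$ commutes with translations,
\[
Y(z)-Y(z-he_2)=BP+Q\,G_1Q+\tfrac14B\,G_1B .
\]
Hence the contribution of the plane to $J_1$ is
\[
BP-Q\,G_1Q-\tfrac14B\,G_1B=Y(z)-Y(z-he_2)-2Q\,G_1Q-\tfrac12B\,G_1B .
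\]
Multiply by $h\phi$, where $\phi=\partial_1\psi$, and sum by parts. The terms in $Y$ give $-h^2\sum\partial_{12}\psi\,PQ$, up to the stated error. For $w=Q$ and $w=B$ we have
\[
\sum\phi\,w\,G_1w=-\frac12\sum\big(\phi(z+he_1)-\phi(z)\big)\,w(z)\,w(z+he_1)
\]
and $w(z+he_1)=w(z)+O(m)$. So the other terms give $h^2\sum\partial_{11}\psi\,(Q^2+\frac14B^2)$. Adding the symmetric formula for $J_2$ yields $h^2$ times \eqref{contr}.
\end{proof}

\begin{lemma}\label{step}
Let $v$ be a grid function, let $\xi$ have finite support, and let $\psi=\chi^2$ with $\chi\in C^3(\R^n)$. Then
\begin{multline*}
\frac1\lambda\sum\psi\big(E(v+\lambda\xi)-E(v)\big)
=\sum\Big\{-2\psi\big(\xi\tr H-\sigma(H)+V^2\big)+\lambda E(\chi\xi)\\
-2h\xi\,\nabla\psi\cdot G+h^2(D^2\psi)^\sharp:\cE\Big\}+\mathcal R,
\end{multline*}
where
\[
|\mathcal R|\lesssim\sum\Big(h^2\big([\psi]_2+[\chi]_1^2\big)(d+|\xi|)|\xi|+h^3[\psi]_3d^2\Big).
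\]
\end{lemma}

\begin{proof}
We have $\sum\psi E(v)=\sum_{e}\psi_e(\delta_ev)^2$, where $e$ runs over the edges, $\delta_e$ is the difference along $e$, and $\psi_e$ is the mean of $\psi$ at the endpoints. The left side is therefore
\[
2\sum_e\psi_e\,\delta_ev\,\delta_e\xi+\lambda\sum_e\psi_e(\delta_e\xi)^2 .
\]
The first term equals $-2\sum\xi\,\big(\psi\tr H+h\nabla\psi\cdot G+O(h^2[\psi]_2d)\big)$. For the second, let a prime mark the other endpoint of $e$. Then
\[
\psi_e(\xi-\xi')^2-(\chi\xi-\chi'\xi')^2=(\psi_e-\psi)\xi^2+(\psi_e-\psi')\xi'^2-(\chi-\chi')^2\xi\xi' ,
\]
and the sum of $\psi_e-\psi(z)$ over the edges at $z$ is $O(h^2[\psi]_2)$. It remains to insert \eqref{p1}.
\end{proof}

The time step enters through the term $\lambda E(\chi\xi)$. Put $\kappa=1-4(n-1)^2\lambda_0>0$. Since $\sum E(f)\le4n\sum f^2$, condition \eqref{cfl} gives
\begin{equation}\label{inv}
\lambda\sum E(f)\le(1-\kappa)\frac n{n-1}\sum f^2 .
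\end{equation}
We also need a finer inequality.

\begin{lemma}\label{fourier}
Let $f$ and $X$ be finitely supported functions on the nodes and on the edges, respectively. Let $X_i^\pm(z)$ be the value of $X$ on the edge joining $z$ to $z\pm he_i$, and set $g=\frac12\sum_i(X_i^++X_i^-)$ and $Y_i=\frac12(X_i^+-X_i^-)$. Then
\[
\sum\Big\{\frac n{n-1}f^2-\lambda E(f)+2fg+g^2+\sum_iY_i^2\Big\}\ge\frac\kappa{n-1}\sum f^2 .
\]
\end{lemma}

\begin{proof}
The left side is affine in $\lambda$, and at $\lambda=0$ it is at least $\frac1{n-1}\sum f^2$. So it suffices to show that it is nonnegative at $\lambda=1/(4(n-1)^2)$. Take Fourier transforms, locating each edge at its midpoint. At the frequency $\omega\in[-\pi,\pi]^n$ let $c_i=\cos(\omega_i/2)$ and $q=\sum_ic_i^2$. Then $\hat g=\sum_ic_i\hat X_i$, and the integrand is
\[
\Big(1+\frac{q-1}{(n-1)^2}\Big)|\hat f|^2+2\operatorname{Re}\big(\overline{\hat f}\hat g\big)+|\hat g|^2+\sum_i(1-c_i^2)|\hat X_i|^2 .
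\]
If $q\ge1$, this is at least $|\hat f+\hat g|^2$. If $0<q<1$, the first coefficient is at least $q$, and the last sum is at least $(1-q)\sum_i|\hat X_i|^2\ge(1-q)|\hat g|^2/q$. The integrand is then at least $|q\hat f+\hat g|^2/q$.
\end{proof}

\section{Convergence analysis}
We first prove that the functions $u_h$ are equicontinuous. Then we estimate the recovered Hessian, derive an energy inequality for functions of $u_h$, and identify the limit.

From now on \eqref{cfl} holds, the symbols $G,H,V,E,d,\xi,\nu$ refer to $u^k$, and $\Pi=I-\nu\otimes\nu$. Constants may depend on $n$, $\lambda_0$, $T$ and $u_0$. Let $N$ be the least integer with $t_N\ge T$, and put
\[
\av f=\lambda h^{n-2}\sum_{k=0}^{N-1}\sum f^k,\qquad \rho=|H\Pi| .
\]
Note that $|\xi|\lesssim\rho\lesssim d$.

\subsection{Energy and H\"older estimates}
Apply Lemma \ref{step} with $\chi=1$. By \eqref{alg1} and \eqref{inv},
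\[
\sum E(u^{k+1})+\lambda\sum(\kappa\rho^2+2V^2)\le\sum E(u^k).
\]
Since $h^{n-2}\sum E(u^0)\lesssim1$ and $\lambda N\lesssim h^{-2}$, it follows that
\begin{equation}\label{energy}
\av{\rho^2+V^2}\lesssim1,\qquad\av{d^2}\lesssim h^{-2}.
\end{equation}
The next result takes the place of the maximum principle.

\begin{theorem}\label{holder}
For $0\le k\le N$ and $|x-x'|\le1$,
\begin{equation}\label{hol}
|u_h(x,t_k)-u_h(x',t_k)|\lesssim|x-x'|^{1/2}.
\end{equation}
In particular $d\lesssim h^{1/2}$. The functions $u_h$ are uniformly bounded and uniformly equicontinuous on $\R^n\times[0,T]$.
\end{theorem}

\begin{proof}
Huisken's kernel $\psi(x,s)=s^{-(n-1)/2}\exp(-|x-x_0|^2/(4s))$ satisfies
\begin{equation}\label{huisken}
-\partial_s\psi\,I+(D^2\psi)^\sharp+\frac{\nabla\psi\otimes\nabla\psi}{\psi}=0 .
\end{equation}
Fix $l\le N$ and $h\le r\le1$. For $k\le l$ set $s_k=r^2+t_l-t_k$ and
\[
\Theta_k=\sup_{x_0}\ h^{n-2}\sum\psi(\cdot,s_k)E(u^k).
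\]
Since $u_0$ is Lipschitz, $\Theta_0\lesssim s_0^{1/2}\lesssim1$.

Let $k<l$ and $s=s_{k+1}\ge h^2$. Write $\psi=\psi(\cdot,s)=\chi^2$ and $y=|z-x_0|/\sqrt s$. For $j\le3$ we have $[\chi]_j\lesssim s^{-j/2}e^{Cy}\chi$ and $[\psi]_j\lesssim s^{-j/2}e^{Cy}\psi$. Thus the remainder in Lemma \ref{step} is bounded by a multiple of
\begin{equation}\label{err}
\sum e^{Cy}\psi\,\big(h^2s^{-1}d\,|\xi|+h^3s^{-3/2}d^2\big).
\end{equation}
In Lemma \ref{fourier} take $f=\chi\xi$. On the edge from $z$ to $z+he_i$ take $X=2h\,\partial_i\chi\,a_i^+(z)$, with $\partial_i\chi$ evaluated at the midpoint. Then
\[
g=2h\nabla\chi\cdot G+O(h^2[\chi]_2d),\qquad Y_i=h\,\partial_i\chi\,H_{ii}+O(h^2[\chi]_2d).
\]
Up to errors of the form \eqref{err}, this gives
\[
2fg=2h\xi\,\nabla\psi\cdot G,\qquad g^2+\sum_iY_i^2=h^2\,\frac{\nabla\psi\otimes\nabla\psi}\psi:\cE .
\]
Moreover $2\psi(\xi\tr H-\sigma(H))\ge\frac n{n-1}f^2$ by \eqref{alg1}. Lemmas \ref{step} and \ref{fourier} and identity \eqref{huisken} now yield
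\[
\frac1\lambda\sum\psi\big(E(u^{k+1})-E(u^k)\big)\le h^2\sum\partial_s\psi\,E(u^k)-\frac\kappa{n-1}\sum\psi\xi^2 ,
\]
again up to \eqref{err}.

Let $\varpi=s^{-(n-1)/2}e^{-y^2/8}$. By Young's inequality and $h^2\le s$, the negative term absorbs the part of \eqref{err} containing $\xi$, leaving an error $O(h^3s^{-3/2}\sum\varpi d^2)$. Since $\Delta t\le s/4$, we also have
\[
\psi(\cdot,s_k)=\psi+\lambda h^2\partial_s\psi+O(\lambda h^4s^{-2}\varpi).
\]
Covering $\R^n$ by balls of radius $\sqrt s$ with bounded overlap shows that $h^{n-2}\sum\varpi d^2\lesssim\Theta_k$. Therefore
\[
\Theta_{k+1}\le\big(1+C\Delta t\,h\,s_{k+1}^{-3/2}\big)\Theta_k .
\]
As $\sum_{k<l}\Delta t\,h\,s_{k+1}^{-3/2}\lesssim h/r\le1$, we obtain $\Theta_l\lesssim1$. Consequently
\[
\int_{|x-x_0|<r}|\nabla u_h(x,t_l)|^2\,dx\lesssim r^{n-1}
\]
for $h\le r\le1$. The choice $r=h$ gives $E\lesssim h$, hence $|\nabla u_h|^2\lesssim h^{-1}$, so the bound also holds for $r<h$. Morrey's Dirichlet growth theorem \cite[Theorem 7.19]{GT} turns it into \eqref{hol}.

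Finally, the Cauchy--Schwarz inequality and \eqref{energy} give
\[
h^n\sum|u^k-u^l|^2\le|t_k-t_l|\av{\xi^2}\lesssim|t_k-t_l| .
\]
Together with \eqref{hol}, this implies $\|u^k-u^l\|_\infty\lesssim|t_k-t_l|^{1/(2n+2)}$, and the last assertion follows.
\end{proof}

\subsection{Estimates for the recovered Hessian}
The energy estimate does not control $\nu\cdot H\nu$. We show that the products in which this entry will occur are nevertheless small. Set
\[
W=\rho+V,\qquad\mu=W+\sum_{i<j}|H_{ij}|,\qquad\theta=\max_{i\ne j}|\nu_i\nu_j|,\qquad b=\theta|G| .
\]
We have $G=|G|\nu$ and
\begin{equation}\label{rank}
H=(\nu\cdot H\nu)\,\nu\otimes\nu+O(\rho).
\end{equation}
Hence, for $i\ne j$,
\begin{equation}\label{pt}
|\xi|+m\lesssim\mu\lesssim d,\qquad\theta|H|\lesssim\mu,\qquad|\nu_jH_{ii}|\lesssim\mu,\qquad|\nu_jG_i|\le b .
\end{equation}

\begin{lemma}\label{small}
The following estimates hold:
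\[
\av{\mu^2}\lesssim h^{-1},\qquad\av{d^2\mu^2}\lesssim h^{1/5},\qquad\av{|H|\mu^2}\lesssim h^{1/10},\qquad\av{b^2d^4}\lesssim h^{1/6}.
\]
\end{lemma}

\begin{proof}
We use the notation \eqref{plane} for $u^k$; all ordered pairs of coordinates are treated alike. For an edge $e$ from $z$ to $z'=z+he_1$, a prime denotes evaluation at $z'$. The number $m_e=Q'-Q$ is the mean of the mixed differences on the two squares of the $(1,2)$ plane that contain $e$. Hence
\begin{equation}\label{me}
|m_e-M|\le2V,\qquad|m_e-M'|\le2V',\qquad|Q|,|Q'|\le\min(d,d').
\end{equation}

\emph{Step 1.} Since $M=G_1Q$, summation by parts and \eqref{me} give
\begin{equation}\label{M3}
\sum M^2\lesssim\sum dV,\qquad\sum|M|^3=-\sum Q\,G_1(M|M|)\lesssim\sum d\mu V .
\end{equation}
The first bound and \eqref{energy} prove the first estimate.

\emph{Step 2.} Let $M_\ell(z)$ be the mean of $M$ over the $\ell\times\ell$ block of nodes in the $(1,2)$ plane with lower left corner $z$, where $\ell h\lesssim1$. The sum over the block telescopes, so $|M_\ell|\lesssim\ell^{-2}(\ell h)^{1/2}$ by \eqref{hol}. By \eqref{me} and its analogue in the direction $e_2$, we have $\av{(M-M_\ell)^2}\lesssim\ell^2\av{V^2}$. Thus
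\[
\av{d^2M^2}\lesssim h\ell^{-3}\av{d^2}+h\ell^2\av{V^2}\lesssim h^{-1}\ell^{-3}+h\ell^2 .
\]
Choose $\ell=\lceil h^{-2/5}\rceil$. Since $\av{d^2W^2}\lesssim h$, the second estimate follows. It implies
\begin{equation}\label{dmw}
\av{d\mu W}\lesssim h^{1/10},\qquad\av{d^2\mu}\lesssim h^{-9/10}.
\end{equation}

\emph{Step 3.} At a given node, choose $i$ with $|\nu_i|$ maximal. By \eqref{rank}, $|H|\lesssim|H_{ii}|+\rho$ and $\mu\lesssim W+\sum_{j\ne i}|H_{ij}|$. So $|H|\mu^2\lesssim\sum_{j\neq i}|H_{ii}|H_{ij}^2+d\mu W$, and the third estimate will follow from
\begin{equation}\label{AM}
\sum|A|M^2\lesssim\sum d\mu W .
\end{equation}

Let $w=(\operatorname{sgn}Q)M|M|$, with $\operatorname{sgn}0=0$. For an edge $e$ as above, let
\[
X_e=|u^k(z')-u^k(z)|,\qquad Z_e=X_e\,|\operatorname{sgn}Q'-\operatorname{sgn}Q|\,m_e^2\ge0 .
\]
Since $m_e=Q'-Q$ and the sign function is nondecreasing, \eqref{me} gives
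\[
X_e(w'-w)=Z_e+O(d\mu V+d'\mu'V').
\]
Denote by subscripts $\pm$ the two edges at $z$ in the direction $e_1$, and set
\[
L=(X_+-X_-)\,w+\tfrac12(Z_++Z_-).
\]
Summation by parts yields $\sum L\lesssim\sum d\mu V$. In view of \eqref{M3}, inequality \eqref{AM} therefore follows from the pointwise bound
\begin{equation}\label{claim}
|A|M^2\le5L+C\big(|M|^3+d\mu W\big).
\end{equation}

To prove it, note that $|X_+-X_-|\le|A|$, so $L\ge-|A|M^2$. This gives \eqref{claim} when $|M|\le100W$ or $|A|\le10|M|$.

Suppose that $100W<|M|<|A|/10$. Let $\tau=\tau_1e_1+\tau_2e_2$ be a unit vector orthogonal to $\nu$. Then $|A\tau_1+M\tau_2|\le\rho<|M|/100$. Hence $|\tau_1|\le0.101$, $|\tau_2|\ge0.99$, and $A\tau_1=-cM\tau_2$ for some $c\in[0.98,1.02]$. From $P\tau_1+Q\tau_2=0$ we get
\[
Q=cPM/A .
\]
Since $X_+^2-X_-^2=2PA$, it follows that $(X_+-X_-)w=|X_+-X_-|M^2$.

If $a_1^+a_1^-\le0$, then $|A|=|X_+-X_-|$ and \eqref{claim} holds. Otherwise
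\[
|A|=|X_+-X_-|+2\min(X_+,X_-),\qquad|P|\le|A|/2,
\]
and so $|Q|\le0.51|M|$. By \eqref{me}, $Q(z\pm he_1)$ differs from $Q\pm M$ by at most $0.02|M|$. These two values therefore have opposite signs, and $\operatorname{sgn}Q$ jumps on at least one of the two edges. Thus $Z_++Z_-\ge0.96\min(X_+,X_-)M^2$, and \eqref{claim} holds again.

\emph{Step 4.} Let $F=PQ^2$. Then
\[
F'-F=\tfrac12QQ'(A+A')+(PQ+P'Q')\,m_e .
\]
By \eqref{pt}, $|QA|\lesssim d\mu$, and hence $|F'-F|\lesssim d^2\mu+d'^2\mu'$. Let $P_\ell$ be the mean of $P$ over $\ell$ consecutive nodes in the direction $e_1$, starting at $z$. By \eqref{hol}, $|P_\ell|\lesssim(h/\ell)^{1/2}$. Write $PF=P_\ell F+(P-P_\ell)F$ and, in the sum of the second term, move the averaging onto $F$. This gives
\[
\av{P^2Q^2}\lesssim(h/\ell)^{1/2}\av{d^3}+h^{1/2}\ell\,\av{d^2\mu}\lesssim h^{-1}\ell^{-1/2}+h^{-1/2}\ell .
\]
With $\ell=\lceil h^{-1/3}\rceil$ we obtain $h\av{P^2Q^2}\lesssim h^{1/6}$. Finally, by \eqref{pt},
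\[
b^2d^4\lesssim h\,b^2\big(|G|^2+|H|^2+V^2\big)\lesssim h\max_{i\ne j}\,(G_iu^k)^2(G_ju^k)^2+h\,d^2\mu^2 ,
\]
which proves the last estimate.
\end{proof}

\subsection{Relabeling the level sets}
If $u$ solves \eqref{pde}, so does any function of $u$. The scheme has this invariance only approximately. Fix $\Phi\in C^\infty(\R)$ and let
\[
v^k=\Phi(u^k),\qquad\tilde\xi^k=(v^{k+1}-v^k)/\lambda .
\]
A tilde marks quantities formed from $v^k$, while $\nu$, $\Pi$ and $d$ still refer to $u^k$. Constants may now depend on $\Phi$. Clearly
\[
\tilde d\lesssim d,\qquad|\tilde H|\lesssim|H|+d^2,\qquad\tilde m\lesssim\mu+d^2,\qquad|\tilde\xi|\lesssim\mu .
\]
We call an expression $f$ \emph{negligible} if $\av{|f|}\lesssim h^{1/12}$. By \eqref{energy} and $d\lesssim h^{1/2}$ we have $\av{d^6}\lesssim1$. These bounds, Lemma \ref{small} and the Cauchy--Schwarz inequality show that all of the following are negligible:
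\begin{equation}\label{list}
\begin{gathered}
|H|\mu^2,\quad d\mu V,\quad d^2\mu^2,\quad d^4\mu,\quad bd^2V,\quad b^2d^4,\\
hd^2\mu,\quad hd^5,\quad h^2d\mu,\quad h^2d^3,\quad h^3d^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{chain}
Let $R=\tilde\xi-\nu\cdot\tilde H^\sharp\nu$. Then
\begin{equation}\label{R}
|R|\lesssim\mu^2+bV+\theta d^2\mu+b^2d^2,\qquad|\Pi\tilde G|\lesssim d\mu+bd^2 .
\end{equation}
Consequently $R\,(|H|+d^2+hd)$ and $h|\tilde H||\Pi\tilde G|$ are negligible.
\end{lemma}

\begin{proof}
Fix a node, let $U=u^k(z)$, and write
\[
\gamma(t)=\Phi(U+t)-\Phi(U)-\Phi'(U)t=c_2t^2+c_3t^3+\gamma_4(t),
\]
where $\gamma_4(0)=\gamma_4'(0)=0$ and $|\gamma_4''(t)|\lesssim t^2$. We have $\tilde\xi=\Phi'(U)\xi+O(\mu^2)$ and $\tilde H=\Phi'(U)H+\Gamma$, with
\[
\Gamma_{ii}=\sum_\ep\gamma(a_i^\ep),\qquad\Gamma_{ij}=\frac14\sum_{\ep,\eta}\ep\eta\,\gamma\big(a_i^\ep+a_j^\eta+\ep\eta\,m_{ij}^{\ep\eta}\big).
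\]
The vectors $\tau^{ij}=\nu_je_i-\nu_ie_j$ satisfy $\Pi=\sum_{i<j}\tau^{ij}\otimes\tau^{ij}$. So it suffices to estimate $\tau\cdot\Gamma\tau$ and $\tau\cdot\tilde G$ for $\tau=\tau^{12}$. We have $a_1^\pm=\pm P+A/2$ and $a_2^\pm=\pm Q+B/2$, and \eqref{pt} gives
\[
\tau_1P+\tau_2Q=0,\quad|\tau_1\tau_2|\le\theta,\quad|\tau_1P|=|\tau_2Q|\le b,\quad|\tau_1A|+|\tau_2B|\lesssim\mu .
\]

First delete $m_{12}^{\ep\eta}$ from the arguments in $\Gamma_{12}$. This changes $\tau\cdot\Gamma\tau$ by
\[
c_2\tau_1\tau_2\Big(\sum_{\ep,\eta}m_{12}^{\ep\eta}(\ep P+\eta Q)+2M(A+B)\Big)+O(\theta d^2\mu+\mu^2).
\]
The sum is $O(|G|V)$, because it is unchanged when $M$ is subtracted from each $m_{12}^{\ep\eta}$. Hence the change is $O(bV+\theta d^2\mu+\mu^2)$. What remains is
\[
\mathcal T(\gamma)=\tau_1^2\sum_\ep\gamma(a_1^\ep)+\tau_2^2\sum_\eta\gamma(a_2^\eta)+\frac{\tau_1\tau_2}2\sum_{\ep,\eta}\ep\eta\,\gamma(a_1^\ep+a_2^\eta).
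\]
For the two monomials,
\begin{align*}
\mathcal T(t^2)&=2(\tau_1P+\tau_2Q)^2+\tfrac12(\tau_1^2A^2+\tau_2^2B^2)=O(\mu^2),\\
\mathcal T(t^3)&=3\tau_1^2P^2A+3\tau_2^2Q^2B+6\tau_1\tau_2PQ(A+B)+\tfrac14(\tau_1^2A^3+\tau_2^2B^3)\\
&=O(b^2|H|+d\mu^2)=O(\theta d^2\mu+\mu^2).
\end{align*}
For $|t|,|t'|\le d$ we have $|\gamma_4(t)|\lesssim t^2d^2$ and $|\gamma_4(t+t')-\gamma_4(t)-\gamma_4(t')|\lesssim|tt'|d^2$. Terms that depend on only one of $\ep,\eta$ cancel in the last sum of $\mathcal T$. Therefore $\mathcal T(\gamma_4)=O((b+\mu)^2d^2)$, and the bound for $R$ follows. In the same way,
\[
\tau\cdot\tilde G=c_2(\tau_1PA+\tau_2QB)+O\big((b+\mu)d^2\big)=O(d\mu+bd^2).
\]

Finally, $\theta|H|\lesssim\mu$ and $b|H|\lesssim d\mu$ give
\begin{align*}
|R|(|H|+d^2)&\lesssim|H|\mu^2+d\mu V+d^2\mu^2+d^4\mu+bd^2V+b^2d^4,\\
hd|R|+h|\tilde H||\Pi\tilde G|&\lesssim hd^2\mu+hd^5 .
\end{align*}
All terms on the right appear in \eqref{list}.
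\end{proof}

\begin{theorem}\label{local}
Let $\chi\in C^3$ have compact support in $\R^n\times(0,T)$. Then
\[
\kappa\av{\chi^2\tilde\xi^2}\le2h^2\big\langle\chi\,\big(\chi_tI-(D^2\chi)^\sharp\big):\tilde\cE\big\rangle+Ch^{1/12}.
\]
Here, in the $k$th term of each sum, $\chi$ and its derivatives are evaluated at $t_{k+1}$, and $C$ may depend on $\chi$ and $\Phi$.
\end{theorem}

\begin{proof}
Let $\psi=\chi^2$, and apply Lemma \ref{step} to $v^k$, $\tilde\xi^k$ and $\psi(\cdot,t_{k+1})$. Its remainder is negligible by \eqref{list}. We have $\psi(\cdot,t_{k+1})-\psi(\cdot,t_k)=\lambda(h^2\psi_t+O(h^4))$, and the increments of $\sum\psi(\cdot,t_k)E(v^k)$ add up to zero. Using \eqref{inv}, we obtain
\begin{multline*}
0\le\Big\langle h^2\big(\psi_tI+(D^2\psi)^\sharp\big):\tilde\cE-2\psi\big(\tilde\xi\tr\tilde H-\sigma(\tilde H)+\tilde V^2\big)\\
+(1-\kappa)\tfrac n{n-1}\psi\tilde\xi^2-2h\tilde\xi\,\nabla\psi\cdot\tilde G\Big\rangle+Ch^{1/12}.
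\end{multline*}
Let $\alpha=\nu\cdot\tilde H^\sharp\nu$ and $\beta=\Pi\tilde H\nu$. Both $\alpha$ and $\tilde\xi$ are $O(|H|+d^2)$. So, by Lemma \ref{chain}, we may replace $\tilde\xi$ by $\alpha$ throughout. By \eqref{alg1}, the second and third terms together are then at most
\[
-\kappa\psi\alpha^2-2\psi|\beta|^2-2\psi\sum_{i\ne j}\tilde V_{ij}^2 .
\]
For the last term, \eqref{alg2} and the definition of $J$ give
\[
\alpha\tilde G=\tilde J+(\nu\cdot\tilde G)\beta+\frac12\sum_{i\ne j}\tilde H_{ii}\tilde V_{ij}e_j+O(|\tilde H||\Pi\tilde G|).
\]
We apply \eqref{p2} to $\tilde J$, which reverses the sign of the term containing $(D^2\psi)^\sharp$. All errors are negligible, and hence
\[
\kappa\av{\psi\alpha^2}\le\big\langle h^2\big(\psi_tI-(D^2\psi)^\sharp\big):\tilde\cE+\mathcal S\big\rangle+Ch^{1/12},
\]
where
\[
\mathcal S=-2\chi^2|\beta|^2-4h\chi\,(\nu\cdot\tilde G)\,\nabla\chi\cdot\beta-\sum_{i\ne j}\big(2\chi^2\tilde V_{ij}^2+2h\chi\,\partial_j\chi\,\tilde H_{ii}\tilde V_{ij}\big).
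\]
Completing the squares, and using $\beta=\Pi\beta$ and $|\Pi\tilde G|\lesssim d^2$, we find
\begin{align*}
\mathcal S&\le2h^2(\nu\cdot\tilde G)^2|\Pi\nabla\chi|^2+\frac{h^2}2\sum_{i\ne j}(\partial_j\chi)^2\tilde H_{ii}^2\\
&=2h^2(\nabla\chi\otimes\nabla\chi)^\sharp:\tilde\cE+O(h^2d^3).
\end{align*}
The theorem follows, since $D^2\psi=2\chi D^2\chi+2\nabla\chi\otimes\nabla\chi$ and $\alpha^2-\tilde\xi^2$ is negligible.
\end{proof}

\subsection{Convergence to the viscosity solution}
We can now prove the main result.

\begin{theorem}\label{main}
Let $n\ge2$, let $u_0$ be Lipschitz and constant outside a bounded set, and let $u$ be the viscosity solution of \eqref{pde}. Let $u_h$ be given by \eqref{scheme}, with any choice of directions at the critical nodes and with $\Delta t$ satisfying \eqref{cfl}. Then, for every $T>0$,
\[
u_h\to u\quad\text{locally uniformly on }\R^n\times[0,T]\quad\text{as }h\to0 .
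\]
\end{theorem}

\begin{proof}
By Theorem \ref{holder}, every sequence $h\to0$ has a subsequence along which $u_h$ converges locally uniformly. The limit $\bar u$ is bounded and uniformly continuous, and $\bar u(\cdot,0)=u_0$. By uniqueness, it suffices to show that $\bar u$ is a viscosity solution. Since $-u^k$ also satisfies \eqref{scheme}, we need only show that $\bar u$ is a subsolution.

Suppose that it is not. Then there are a smooth $\varphi$ and a point $(x_0,t_0)$ with $0<t_0<T$ at which $\bar u-\varphi$ has a strict local maximum, $\bar u=\varphi=c$, and $\varphi_t>\nu\cdot(D^2\varphi)^\sharp\nu$ for every direction $\nu$ of $\nabla\varphi$. For a unit vector $\nu$, the quantity
\[
\nu\cdot(\nabla\varphi\otimes\nabla\varphi)^\sharp\nu=|\nabla\varphi|^2-(\nu\cdot\nabla\varphi)^2
\]
is positive unless $\nu$ or $-\nu$ is such a direction. By compactness of the unit sphere, there are $\Lambda,c_0>0$ such that
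\begin{equation}\label{strict}
\varphi_tI-(D^2\varphi)^\sharp+\Lambda(\nabla\varphi\otimes\nabla\varphi)^\sharp\ge c_0I
\end{equation}
on a space-time ball $B_r$ about $(x_0,t_0)$ with closure in $\R^n\times(0,T)$. Decrease $r$, and then choose $0<\delta\le2/\Lambda$, so that
\[
|\varphi-c|\le2/\Lambda\ \text{ on }B_r,\qquad\bar u-\varphi\le-3\delta\ \text{ on }B_r\setminus B_{r/2}.
\]
Let $\Phi$ be smooth, with $\Phi=0$ on $(-\infty,c-\delta]$ and $\Phi'>0$ elsewhere. Let $w=(c+\delta-\varphi)_+$ and $\chi=\zeta w^5$, where $\zeta\ge0$ is smooth, supported in $B_r$, and equal to $1$ on $B_{r/2}$.

At points of $B_r\setminus B_{r/2}$ with $\chi>0$ we have $\bar u<c-2\delta$. By uniform convergence, $\tilde\cE=0$ at such grid points when $h$ is small. On $B_{r/2}$, the bound $w\le4/\Lambda$ and \eqref{strict} give
\[
\chi_tI-(D^2\chi)^\sharp=-5w^4\big(\varphi_tI-(D^2\varphi)^\sharp\big)-20w^3(\nabla\varphi\otimes\nabla\varphi)^\sharp\le-5c_0w^4I .
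\]
Since $\tilde\cE$ is positive semidefinite, Theorem \ref{local} implies
\[
\big\langle\mathbf 1_{B_{r/2}}\big(w^{10}\tilde\xi^2+h^2w^9\tilde E\big)\big\rangle\to0 .
\]
Let $v_h$ be the interpolant of the $v^k$. The sums $\av{\tilde\xi^2}$ and $h^2\av{\tilde E}$ control, cell by cell, the space-time integrals of $|\partial_tv_h|^2$ and $|\nabla v_h|^2$. As $w(x_0,t_0)=\delta>0$, both derivatives tend to zero in $L^2$ near $(x_0,t_0)$. Since $v_h\to\Phi(\bar u)$ and $\Phi$ is strictly increasing near $c$, the function $\bar u$ is constant near this point.

Hence $\varphi$ has a local minimum at $(x_0,t_0)$. There $\varphi_t=0$, $\nabla\varphi=0$ and $D^2\varphi\ge0$, so that $(D^2\varphi)^\sharp\ge0$. This contradicts \eqref{strict}.
\end{proof}

\begin{remark}
By Theorem \ref{main}, the computed fronts $\{u_h(\cdot,t)=0\}$ can accumulate only on the level set flow $\{u(\cdot,t)=0\}$. If the latter has measure zero, the indicator function of $\{u_h(\cdot,t)>0\}$ converges in $L^1_{\rm loc}$ to that of $\{u(\cdot,t)>0\}$. A truncated signed distance function is an admissible $u_0$, so the initial front may be the boundary of any bounded open set.
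\end{remark}

\section{Concluding remarks}
We have shown that the central difference level set method for mean curvature flow converges to the viscosity solution in every dimension. The factorization of the recovered Hessian into commuting differences led to weighted energy estimates, and these replaced the discrete comparison principle.

For $n=2$, condition \eqref{cfl} agrees with the customary bound $\Delta t<h^2/(2n)$ of \cite{OF}. For $n\ge3$ it is more restrictive, and we do not know whether the customary bound suffices. Our argument gives no rate of convergence, and it does not cover forcing terms or reinitialization.

\end{document}
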